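\documentclass[a4paper,12pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem*{claim}{Claim}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Dcal}{\mathcal{D}}
\newcommand{\Kbar}{\overline{K}}
\newcommand{\kbar}{\overline{k}}
\newcommand{\Ybar}{\overline{Y}}
\newcommand{\pihat}{\widehat{\pi}_1}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
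\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Grothendieck's Hom-conjecture over function fields]{Grothendieck's Hom-conjecture over function fields with arbitrary constants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Hom-form of Grothendieck's anabelian conjecture for non-isotrivial hyperbolic curves over a function field $K$ whose field of constants is any field of characteristic zero, for instance $K=\CC(t)$. As a consequence, the birational Hom-conjecture holds over $K$ in every dimension. The proof rests on the Hodge theory of rank one local systems and its singularity at the trivial character.
\end{abstract}

\maketitle

\section{Introduction}

Anabelian geometry asks how much of a variety $X$ over a field $K$ is visible in its fundamental group. Fix a nonempty set $\Sigma$ of primes. Let $\Delta_X$ be the maximal pro-$\Sigma$ quotient of $\pi_1(X_{\Kbar})$, and let $\Pi_X$ be the quotient of $\pi_1(X)$ which fits into the exact sequence
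$$
1\longrightarrow \Delta_X\longrightarrow \Pi_X\longrightarrow G_K\longrightarrow 1,
$$
where $G_K$ is the absolute Galois group. Let $Y$ be a hyperbolic curve over $K$, i.e., a smooth curve of genus $g$ with $r$ cusps and $2g-2+r>0$. Functoriality gives a map
\begin{equation}\label{theMap}
\Hom^{\mathrm{dom}}_K(X,Y)\longrightarrow \Hom^{\mathrm{open}}_{G_K}(\Pi_X,\Pi_Y)/\Delta_Y
\end{equation}
from dominant morphisms to continuous homomorphisms over $G_K$ with open image, taken up to conjugation by $\Delta_Y$.

In \cite{Gro83}, Grothendieck conjectured that \eqref{theMap} is bijective if $K$ is finitely generated over $\QQ$ and $\Sigma$ contains all primes. After work of Nakamura \cite{Nak90} and Tamagawa \cite{Tam97} on isomorphisms of affine curves, Mochizuki \cite{Moc99} proved the conjecture, its pro-$p$ version and its birational version over all subfields of finitely generated extensions of $\QQ_p$. These proofs depend on the arithmetic of the constants, through Frobenius elements or $p$-adic Hodge theory.

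Over a field such as $\CC(t)$, the Galois action is only the monodromy of a family of curves. The question whether this suffices is known as the geometric version of the Grothendieck conjecture. Using profinite Dehn twists, Hoshi and Mochizuki \cite{HM12} answered it for automorphisms of the universal curve over the moduli stack of pointed curves, and Tsujimura \cite{Tsu21} for universal curves over Hurwitz stacks. For isomorphisms of discrete fundamental groups, the answer is the rigidity theorem of Imayoshi and Shiga \cite{IS88}. Xu's profinite rigidity theorem for hyperbolic $3$-manifolds \cite{Xu26} offers a route from profinite to discrete isomorphisms, but it does not apply to pro-$\ell$ groups or to homomorphisms with a kernel. We are not aware of an earlier result on the Hom-form over a function field with algebraically closed constants. We prove it for all non-isotrivial curves.

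Let $k$ be any field of characteristic zero and let $K$ be a finitely generated extension of $k$. A hyperbolic curve $Y$ over $K$ is \emph{non-isotrivial} if $Y_{\Kbar}$ is not the base change of a curve over $\kbar$.

\begin{theorem}\label{mainTheorem}
Let $Y$ be a non-isotrivial hyperbolic curve over $K$. Let $X$ be a smooth geometrically connected variety over $K$, or the generic point of such a variety. Then the map \eqref{theMap} is bijective for every nonempty set $\Sigma$ of primes.
\end{theorem}

No compatibility with the cusps is assumed. The case $X=Y$ shows that the centralizer of the monodromy in $\Out(\Delta_Y)$ is the finite group $\Aut_K(Y)$. For function fields, the hypothesis of non-isotriviality disappears. We write $\Pi_L$ and $\Delta_L$ for the groups attached to $\Spec L$.

\begin{corollary}\label{birational}
Suppose that $K$ is not algebraic over $k$, and let $L$ and $M$ be finitely generated regular extensions of $K$. Then the natural map
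$$
\Hom_K(M,L)\longrightarrow \Hom^{\mathrm{open}}_{G_K}(\Pi_L,\Pi_M)/\Delta_M
$$
from the set of $K$-embeddings is bijective.
\end{corollary}

The proof has three parts. First, we attach to each unitary character of a fiber the singular values of the derivative of the twisted period map. They are determined by the monodromy, and as functions of the character they have exactly one singular point. This forces an equivariant homomorphism to induce morphisms of integral Hodge structures on all coverings (Proposition \ref{hodge}). Second, a homomorphism with this property yields a holomorphic map, because otherwise a certain Stein surface would carry a nonzero homology class without holomorphic periods (Proposition \ref{torelli}). Third, the monodromy fixes no nontrivial conjugacy class (Proposition \ref{noInvariants}), which reduces the theorem to projective varieties.

Passing through the Jacobians of all coverings is also a step in \cite{Moc99}. Derivatives of period maps with unitary coefficients were used to study monodromy by Landesman and Litt \cite{LL24}. Integrality statements for profinite isomorphisms of $3$-manifold groups were obtained by other methods in \cite{Liu23} and \cite{Han26}.

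Section \ref{preliminaries} collects basic lemmata and explains the role of characters. The three propositions are proved in Section \ref{twisted}. In Section \ref{proofs}, we deduce Theorem \ref{mainTheorem} and Corollary \ref{birational}.

\section{Preliminaries and Motivation}\label{preliminaries}

We keep $k$, $K$ and $\Sigma$ as above and fix a prime $\ell\in\Sigma$. Homomorphisms of profinite groups are continuous.

We use the following standard facts. Fundamental groups of varieties in characteristic zero do not change under extension of algebraically closed base fields. For a hyperbolic curve $Y$, the group $\Delta_Y$ is torsion-free, its cuspidal inertia groups are nontrivial, and its open subgroups have trivial centralizer (see \cite[\S 1]{MT08}). Its $\ell$-adic cohomology is that of $Y_{\Kbar}$. An open subgroup $N\subset\Delta_Y$ is the group $\Delta_{Y_N}$ of a covering $Y_N\to Y_{\Kbar}$, whose smooth compactification we denote by $\Ybar_N$.

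\begin{lemma}\label{covers}
Let $Y$ be non-isotrivial. Then so is every connected finite \'etale covering of $Y_{\Kbar}$. For every sufficiently small open normal subgroup $N\subset\Delta_Y$, the curve $\Ybar_N$ is non-isotrivial of genus at least $3$.
\end{lemma}

\begin{proof}
If a hyperbolic curve over $\Kbar$ is defined over $\kbar$, then so are its finite \'etale coverings and its finitely many automorphisms. The first statement follows by writing $Y_{\Kbar}$ as a quotient of the Galois closure of the covering. For small $N$, the degree of $Y_N$ and the ramification indices at all cusps are large, so the genus is at least $3$. If $\Ybar_N$ were defined over $\kbar$, the same would hold for its quotient $\Ybar$ and for the branch locus, which is the set of cusps.
\end{proof}

\begin{lemma}\label{unique}
Let $Y$ be projective of genus $g\geq 2$, and let $X$ be as in Theorem \ref{mainTheorem}. Two dominant morphisms $X_{\Kbar}\to Y_{\Kbar}$ which induce the same map on $H^1(\,\cdot\,,\ZZ_\ell)$ are equal.
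\end{lemma}

\begin{proof}
Embed $Y_{\Kbar}$ in its Jacobian. The difference of the two morphisms is zero on $H^1$, hence a constant $c$. Translation by $c$ preserves the curve and acts trivially on its cohomology. It has Lefschetz number $2-2g\neq 0$, so it has a fixed point and $c=0$.
\end{proof}

Most of the work takes place over $\CC$. Let $B$ be a smooth connected complex algebraic variety with a point $o$ and a tangent vector $\xi$ at $o$. A \emph{family} is a smooth projective morphism $\Ccal\to B$ whose fibers are connected curves of genus at least $2$. We write $C$ for the fiber of $\Ccal$ over $o$, and likewise $D$ for that of $\Dcal$. There is an exact sequence
$$
1\longrightarrow\Delta_C\longrightarrow\Pi_{\Ccal}\longrightarrow\pihat(B,o)\longrightarrow 1.
$$
Every open subgroup of $\Delta_C$ is cut out by an open subgroup of $\Pi_{\Ccal}$. Thus the corresponding covering of $C$ is the fiber of a family over a finite \'etale covering of $B$, to which we lift $o$ and $\xi$.

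Let $\theta$ be the derivative of the period map along $\xi$. It is the endomorphism of $H^1(C,\CC)$ which kills $H^{0,1}$ and maps $H^{1,0}$ to $H^{0,1}$ by cup product with the Kodaira--Spencer class. Let $\theta^*$ be its adjoint for the Hodge metric. We call the family \emph{moving} if $\theta\neq 0$. Coverings of a moving family are moving.

\begin{lemma}\label{spreading}
Let $k$ be algebraically closed. Let $X$ and $Y$ be smooth projective curves of genus at least $2$ over $K$, with $Y$ non-isotrivial. There are families $\Ccal$ and $\Dcal$, with $\Dcal$ moving, and a surjection $G_K\to\pihat(B,o)$ along which $\Pi_{\Ccal}$ and $\Pi_{\Dcal}$ pull back to $\Pi_X$ and $\Pi_Y$, such that the following holds.
\begin{enumerate}
\item[(a)] Every surjection $\Pi_X\to\Pi_Y$ over $G_K$ descends to a surjection $\Pi_{\Ccal}\to\Pi_{\Dcal}$ over $\pihat(B,o)$.
\item[(b)] For every nonconstant holomorphic map $C\to D$, there is a morphism $X_{\Kbar}\to Y_{\Kbar}$ with the same effect on $H^1(\,\cdot\,,\ZZ_\ell)$.
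\end{enumerate}
\end{lemma}

\begin{proof}
Spread out $X$ and $Y$ over a smooth $k$-variety with function field $K$. These data descend to families over a variety $B_0$ over a countable algebraically closed subfield $k_0\subset k$. Let $K_0$ be the algebraic closure of $k_0(B_0)$ in $\Kbar$. An embedding $K_0\subset\CC$ defines families over $B=B_0\otimes_{k_0}\CC$ and a point $o\in B$ which is generic over $k_0$. By Torelli's theorem, the period map of $\Dcal$ is nonconstant. Its derivative is a map of vector bundles defined over $k_0$, so it is nonzero on some vector $\xi$ at $o$.

Let $I$ be the kernel of $G_K\to\pihat(B,o)$. Its preimages in $\Pi_X$ and $\Pi_Y$ are $\Delta_X\times I$ and $\Delta_Y\times I$. Since $\Delta_Y$ has trivial center, a surjection over $G_K$ maps $1\times I$ to $1\times I$. This proves (a). Nonconstant maps to a curve of genus at least $2$ are rigid, hence defined over $K_0$, which proves (b).
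\end{proof}

We recall Deligne's theorem of the fixed part \cite[4.1.1, 4.1.2]{Del71}. For a smooth projective morphism to $B$, the monodromy invariant classes on a fiber are the restrictions of classes on a smooth compactification of the total space. In particular, the Hodge components of an invariant class are invariant and have the same type on all fibers.

\begin{lemma}\label{commute}
Let $\psi\colon H^1(D,\CC)\to H^1(C,\CC)$ be a linear map which commutes with the monodromy. Then $\psi$ and each of its Hodge components commute with $\theta$ and $\theta^*$.
\end{lemma}

\begin{proof}
By the theorem of the fixed part for $\Ccal\times_B\Dcal$, we may assume that $\psi$ is a flat map of one pure type on all of $B$. The Gauss--Manin derivatives along $\xi$ and $\bar\xi$ are sums of a type preserving operator and of $\theta$ and $\theta^*$, respectively. Now compare types in $\nabla\psi=0$.
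\end{proof}

A homomorphism $\Delta_C\to\Delta_D$ has no reason to respect the integral lattices in cohomology. It only gives a map between the characters of finite order of the two curves, and it is integral exactly when this map is continuous for the real topology. Lemma \ref{commute} provides real valued functions of a character which an equivariant homomorphism has to respect. We will see that their singularity forces continuity, and that its leading term determines the Hodge metric.

\section{Twisted differentials}\label{twisted}

Let $C$ be a compact Riemann surface of genus $g\geq 2$ and let $\chi\colon\pi_1(C)\to\CC^*$ be a character. A \emph{$\chi$-form} is a differential form $\omega$ on the universal covering with $h^*\omega=\chi(h)\omega$ for all $h\in\pi_1(C)$. We write $H^1(C,\chi)$ for the cohomology of $\chi$-forms and $P_\chi\in\Pic^0(C)$ for the line bundle of $\chi$. The holomorphic $\chi$-forms of degree one make up the space $F_\chi(C)=H^0(C,\omega_C\otimes P_\chi)$.

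The unitary characters form the real torus $U(C)=H^1(C,\RR)/H^1(C,\ZZ)$, which $\chi\mapsto P_\chi$ identifies with $\Pic^0(C)$. The character of $\beta\in H^1(C,\RR)$ is $e(\beta)=\exp(2\pi i\int\beta)$. For $\chi\in U(C)$, the space $F_\chi(C)$ has the norm $\|\omega\|^2=i\int_C\omega\wedge\bar\omega$. Its dimension is $g-1$ if $\chi\neq 1$.

\subsection{The singularity at the trivial character}

Let $C$ be the fiber of a family, and let $\mu$ be a smooth Beltrami differential representing the Kodaira--Spencer class of $\xi$. For $\chi\in U(C)$, consider the bilinear form
$$
Q_\chi\colon F_\chi(C)\times F_{\chi^{-1}}(C)\longrightarrow\CC,\qquad Q_\chi(\omega,\omega')=\int_C\mu\omega\wedge\omega'.
$$
Let $\sigma_C(\chi)$ be the finite set consisting of $0$ and the squares of the singular values of $Q_\chi$. Suppose that $\chi$ has $\ell$-power order, and let $C'\to C$ be the associated cyclic covering. Pulling back to $C'$ multiplies $Q_\chi$ and the squared norms by the same degree. Hence $\sigma_C(\chi)$ is the set of eigenvalues of $\theta^*\theta$ on the $\chi$-eigenspace of $H^1(C',\CC)$.

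Fix an orthonormal basis of $F_1(C)=H^0(C,\omega_C)$ and let $Q$ be the symmetric matrix of $Q_1$. Write a nonzero class $\beta\in H^1(C,\RR)$ as $v+\bar v$ with $v\in F_1(C)$, and put
$$
q_C(\beta)=\|v\|^2,\qquad E_v=1-\frac{v\,\bar v^{\,t}}{q_C(\beta)},\qquad A_C(\beta)=(E_v^tQE_v)^*(E_v^tQE_v).
$$
Thus $E_v$ is the orthogonal projection to the hyperplane $v^\perp$. The entries of the Hermitian matrix $A_C(\beta)$ are polynomials in $\beta$ and $1/q_C(\beta)$.

\begin{lemma}\label{limit}
The set $\sigma_C(\chi)$ depends continuously on $\chi\in U(C)\setminus\{1\}$. For $\beta\neq 0$ and $t\to 0$, $t\neq 0$, the set $\sigma_C(e(t\beta))$ converges to the set of eigenvalues of $A_C(\beta)$.
\end{lemma}

\begin{proof}
Let $\chi_n\neq 1$ converge to $\chi$, and choose orthonormal bases of the spaces $F_{\chi_n^{\pm1}}(C)$. By Montel's theorem, every subsequence has a further subsequence along which these bases converge locally uniformly on the universal covering. The limits are orthonormal systems of $g-1$ elements of $F_{\chi^{\pm 1}}(C)$, and the matrices of $Q_{\chi_n}$ converge to the matrix of $Q_\chi$ in these systems. If $\chi\neq 1$, the systems are bases, which gives the first statement.

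Represent $\beta$ by the harmonic form $v+\bar v$. If $\omega\in F_{e(t\beta)}(C)$, then $\exp(-2\pi it\int\beta)\,\omega$ is a smooth form on $C$. For $t\neq 0$, Stokes' theorem gives
$$
\int_C\exp\Big(-2\pi it\int\beta\Big)\,\beta\wedge\omega=0.
$$
Hence, for $\chi_n=e(t_n\beta)$ with $t_n\to 0$, both limit systems are bases of $v^\perp$. The second statement follows.
\end{proof}

The hyperplane $v^\perp$ consists of the sections of $\omega_C$ which extend to first order in the direction $\beta$, as in \cite{Kem73} and \cite{GL87}. The next lemma shows that the limit really depends on the direction.

\begin{lemma}\label{pole}
If the family is moving, then the rational function $\tr A_C$ on $H^1(C,\CC)$ has a pole along the irreducible quadric $q_C=0$. In particular, it takes infinitely many values on $H^1(C,\RR)\setminus\{0\}$.
\end{lemma}

\begin{proof}
The trace is the squared Hilbert--Schmidt norm of $E_v^tQE_v$, so
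$$
\tr A_C(\beta)=\tr(Q^*Q)-2\,\frac{\|Qv\|^2}{q_C(\beta)}+\frac{(v^tQv)(\bar v^{\,t}\overline{Q}\bar v)}{q_C(\beta)^2}.
$$
The entries of $v$ and $\bar v$ are independent coordinates on $H^1(C,\CC)$. The form $q_C=\sum v_i\bar v_i$ is irreducible, since $g\geq 2$. As $Q\neq 0$, it divides neither factor of the last numerator.
\end{proof}

\subsection{Equivariant homomorphisms and Hodge structures}

Let $\alpha\colon\Delta_C\to\Delta_D$ be a homomorphism, where $C$ and $D$ have genus at least $2$. Since $H^2(\Delta_D,\ZZ_\ell)=H^2(D,\ZZ_\ell)$ has rank one, there is a number $d\in\ZZ_\ell$ with
\begin{equation}\label{cup}
\int_C\alpha^*x\cup\alpha^*y=d\int_Dx\cup y\qquad\text{for all }x,y\in H^1(D,\ZZ_\ell).
\end{equation}
If $\alpha^*$ preserves integral classes, then $d\in\ZZ$.

\begin{proposition}\label{hodge}
Let $\Ccal$ and $\Dcal$ be families, with $\Dcal$ moving, and let $\alpha\colon\Pi_{\Ccal}\to\Pi_{\Dcal}$ be a surjection over $\pihat(B,o)$. Then $\alpha^*\colon H^1(D,\ZZ_\ell)\to H^1(C,\ZZ_\ell)$ is induced by a morphism of Hodge structures $\psi\colon H^1(D,\ZZ)\to H^1(C,\ZZ)$.
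\end{proposition}

\begin{proof}
We compare the sets $\sigma_D$ and $\sigma_C$, and deduce in turn that $\alpha^*$ is integral, conformal and of type $(0,0)$.

\medskip
\emph{Step 1.} Let $T\subset U(D)$ be the dense subgroup of characters of $\ell$-power order. They are characters of $\Delta_D$, so we have a homomorphism $\alpha^*\colon T\to U(C)$. Let $\chi\in T$, and let $D'$ and $C'$ be the cyclic coverings defined by $\chi$ and $\alpha^*\chi$. Then $\alpha$ induces an injection $H^1(D',\QQ_\ell)\to H^1(C',\QQ_\ell)$. It commutes with the deck group and with the monodromy of the corresponding families. Extend scalars along an embedding $\QQ_\ell\subset\CC$. By Lemma \ref{commute}, the resulting injection commutes with $\theta^*\theta$. Therefore $\sigma_D(\chi)\subset\sigma_C(\alpha^*\chi)$.

Let $\Gamma\subset U(D)\times U(C)$ be the closure of the graph of $\alpha^*$. By Lemma \ref{limit},
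\begin{equation}\label{inclusion}
\sigma_D(\chi)\subset\sigma_C(\chi')\qquad\text{for all }(\chi,\chi')\in\Gamma\text{ with }\chi\neq 1,\ \chi'\neq 1.
\end{equation}

\emph{Step 2.} The compact Lie group $\Gamma$ maps onto $U(D)$. Suppose that it contains a point $(1,\chi_0)$ with $\chi_0\neq 1$. Every nonzero $\beta\in H^1(D,\RR)$ lifts to an element $(\beta,\beta')$ of the Lie algebra of $\Gamma$. Apply \eqref{inclusion} to $(e(t\beta),\chi_0\,e(t\beta'))$ and let $t\to0$. We find that all eigenvalues of $A_D(\beta)$ lie in the finite set $\sigma_C(\chi_0)$, for all $\beta$. This contradicts Lemma \ref{pole}.

So $\Gamma$ is the graph of a continuous homomorphism $U(D)\to U(C)$. It is given by a map $\psi\colon H^1(D,\ZZ)\to H^1(C,\ZZ)$, which agrees with $\alpha^*$ on $T=H^1(D,\QQ_\ell/\ZZ_\ell)$ and hence on $H^1(D,\ZZ_\ell)$. In particular, $\psi$ is injective and commutes with the monodromy.

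\medskip
\emph{Step 3.} Now apply \eqref{inclusion} to $(e(t\beta),e(t\psi\beta))$ and let $t\to 0$. Every eigenvalue of the Hermitian matrix $A_D(\beta)$ is an eigenvalue of $A_C(\psi\beta)$. Thus $A_D(\beta)$ is annihilated by the characteristic polynomial of $A_C(\psi\beta)$. This holds for all real $\beta\neq 0$, so it is an identity of rational functions on $H^1(D,\CC)$.

Let $R$ be the ring of polynomial functions on $H^1(D,\CC)$ with $q_C\circ\psi$ inverted. The identity shows that the eigenvalues of $A_D$ are integral over $R$. As $R$ is integrally closed, $\tr A_D\in R$. By Lemma \ref{pole}, $q_D$ divides $q_C\circ\psi$. Hence there is a constant $c>0$ with $\|\psi x\|^2=c\|x\|^2$ for all $x\in H^1(D,\CC)$.

\medskip
\emph{Step 4.} Let $\psi'$ and $\psi''$ be the components of $\psi$ of types $(0,0)$ and $(-1,1)$. For $v\in H^{1,0}(D)$, Step 3 and \eqref{cup} give
$$
\|\psi'v\|^2+\|\psi''v\|^2=c\|v\|^2,\qquad \|\psi'v\|^2-\|\psi''v\|^2=d\|v\|^2.
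$$
So $\psi''$ is either zero or injective on $H^{1,0}(D)$. For $y\in H^{0,1}(D)$, Lemma \ref{commute} gives $\psi''\theta^*y=\theta^*\psi''y=0$. Since $\theta^*\neq 0$ on $H^1(D,\CC)$, the map $\psi''$ is not injective on $H^{1,0}(D)$. Hence $\psi''=0$, and the real map $\psi$ has type $(0,0)$.
\end{proof}

\subsection{From Hodge structures to holomorphic maps}

Proposition \ref{hodge} yields a homomorphism of Jacobians. Torelli's theorem would now produce a map of curves if this were an isomorphism of polarized Jacobians. The following statement replaces Torelli's theorem for arbitrary surjections. It concerns two single curves.

Let $\alpha\colon\Delta_C\to\Delta_D$ be surjective and put $\Lambda=H_1(D,\ZZ)$. Let $D_n\to D$ be the covering with group $G_n=\Lambda/\ell^n\Lambda$, and let $C_n\to C$ be the $G_n$-covering obtained from it by $\alpha$.

\begin{proposition}\label{torelli}
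Let $D$ have genus $g\geq 3$. Suppose that for every $n\geq 0$ the map $\alpha^*\colon H^1(D_n,\ZZ_\ell)\to H^1(C_n,\ZZ_\ell)$ is induced by a morphism $\psi_n$ of integral Hodge structures. Then there is a holomorphic map $f\colon C\to D$ with $f^*=\psi_0$.
\end{proposition}

\begin{proof}
Let $J=V/\Lambda$ be the Jacobian of $D$ and let $a'\colon D\to J$ be an Abel--Jacobi embedding. The injection $\psi_0$ defines a surjection from the Jacobian of $C$ to $J$, hence a map $a\colon C\to J$. Consider
$$
\Phi\colon C\times D\longrightarrow J,\qquad\Phi(x,y)=a(x)-a'(y).
$$
A curve contracted by $\Phi$ dominates $C$. If there is one, then a translate of $a$ factors through $a'$, which gives $f$. So we assume that $\Phi$ is finite and derive a contradiction.

Let $C_\infty=C\times_JV$ and $D_\infty=D\times_JV$, with projections $u$ and $u'$ to $V$. Their quotients by $\ell^n\Lambda$ are $C_n$ and $D_n$. The surface
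$$
W=(C_\infty\times D_\infty)/\Lambda=(C\times D)\times_JV
$$
is finite over $V$ by $u-u'$, so it is Stein. We will construct a nonzero linear form on $H^2(W,\CC)$ which vanishes on all holomorphic $2$-forms.

We regard each $\chi\in\TT=\Hom(\Lambda,\CC^*)$ as a character of both curves, and $\chi$-forms as forms on $C_\infty$ or $D_\infty$. Let $\langle\ ,\ \rangle$ be the cup product pairing between $\chi$-forms and $\chi^{-1}$-forms. For a compactly supported closed $1$-form $\gamma$ on $C_\infty$, the sum $\gamma(\chi)=\sum_{h\in\Lambda}\chi(h)^{-1}h^*\gamma$ is a closed $\chi$-form, and $\langle\gamma(\chi),x\rangle=\int_{C_\infty}\gamma\wedge x$ for every $\chi^{-1}$-form $x$. The same applies to $D$.

The compactly supported cellular cochains of $C_\infty$ form a finite complex of free $\CC[\Lambda]$-modules, whose specialization at $\chi$ computes $H^*(C,\chi)$. Generically, cohomology commutes with specialization. Hence there are compactly supported closed forms $\gamma_i$ on $C_\infty$ and $\varepsilon_j$ on $D_\infty$, Poincar\'e dual to integral cycles, and a dense Zariski open set $\TT^\circ\subset\TT$ with the following property: for $\chi\in\TT^\circ$, the $\gamma_i(\chi^{\pm1})$ and the $\varepsilon_j(\chi^{\pm1})$ are bases of $H^1(C,\chi^{\pm1})$ and $H^1(D,\chi^{\pm1})$.

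\medskip
\emph{Step 1.} Let $T\subset\TT$ be the group of characters of $\ell$-power order. They extend to $\Lambda_\ell=\Lambda\otimes\ZZ_\ell$, and then linearly to the abstract group ring $\CC[\Lambda_\ell]$. The maps $\psi_n$ are $G_n$-equivariant and compatible with pullback. So for $\chi\in T$ they restrict to an injection $\psi_\chi\colon H^1(D,\chi)\to H^1(C,\chi)$ which does not depend on $n$. The constant $d$ in \eqref{cup} is the same for all $\psi_n$, as one sees on classes pulled back from $D$. Since $\psi_n$ preserves types, $\psi_\chi$ multiplies Hodge norms by $\sqrt d$.

\begin{claim}
For all $i,j$, there is an element $m\in\ZZ[\Lambda_\ell]$ such that
$$
\langle\psi_\chi\varepsilon_j(\chi),\gamma_i(\chi^{-1})\rangle=\chi(m)\qquad\text{for all }\chi\in T.
$$
\end{claim}

Call the left hand side $s(\chi)$. It is bounded on $T$, because the $L^2$-norms of $\varepsilon_j(\chi)$ and $\gamma_i(\chi^{-1})$ are bounded for unitary $\chi$. Let $\varepsilon$ and $\gamma$ be the direct images of $\varepsilon_j$ and $\gamma_i$ on $D_n$ and $C_n$. For characters $\chi$ of $G_n$, we have
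$$
s(\chi)=\sum_{h\in G_n}m_n(h)\chi(h),\qquad\text{where}\quad m_n(h)=\int_{C_n}\psi_n\big((-h)^*\varepsilon\big)\cup\gamma\ \in\ZZ.
$$
By Plancherel's formula, $\sum_hm_n(h)^2\leq\sup|s|^2$. As the $m_n(h)$ are integers, the supports of the $m_n$ have bounded cardinality. By Fourier inversion, $m_n$ is the direct image of $m_{n+1}$, so this cardinality does not decrease with $n$. For large $n$, the support of $m_{n+1}$ therefore maps bijectively to that of $m_n$, with the same values. The limit is the required $m$.

\medskip
\emph{Step 2.} For $\chi\in T\cap\TT^\circ$, there are unique numbers $z_{ij}(\chi)$, not all zero, with
$$
\langle\psi_\chi y,x\rangle=\sum_{i,j}z_{ij}(\chi)\,\langle\gamma_i(\chi),x\rangle\,\langle y,\varepsilon_j(\chi^{-1})\rangle
$$
for all $x\in H^1(C,\chi^{-1})$ and $y\in H^1(D,\chi)$. The matrices $\langle\gamma_i(\chi),\gamma_{i'}(\chi^{-1})\rangle$ and $\langle\varepsilon_j(\chi),\varepsilon_{j'}(\chi^{-1})\rangle$ have Laurent polynomial entries and are invertible on $\TT^\circ$. Let $p$ be the product of their determinants. By the Claim and Cramer's rule, $p(\chi)z_{ij}(\chi)=\chi(w_{ij})$ for certain $w_{ij}\in\CC[\Lambda_\ell]$, not all zero. Since $\psi_\chi$ maps $F_\chi(D)$ to $F_\chi(C)$, we obtain
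\begin{equation}\label{relation}
\sum_{i,j}\chi(w_{ij})\int_{C_\infty}\gamma_i\wedge\omega\int_{D_\infty}\omega'\wedge\varepsilon_j=0\qquad\text{for }\omega\in F_{\chi^{-1}}(C),\ \omega'\in F_\chi(D)
\end{equation}
and all $\chi\in T\cap\TT^\circ$. After multiplying all $w_{ij}$ by one element of $\Lambda_\ell$, we may assume that their parts $w_{ij}^0\in\CC[\Lambda]$ supported on $\Lambda$ are not all zero.

Let $\TT'\subset\TT$ be the set of characters whose line bundle on $C$ is nontrivial. It is the complement of finitely many fibers of $\TT\to\Pic^0(J)$, so it is open and connected. Over $\TT'$, the spaces $F_{\chi^{-1}}(C)$ and $F_\chi(D)$ have constant dimension and form holomorphic vector bundles.

We show that \eqref{relation} holds with $w^0_{ij}$ in place of $w_{ij}$ for all $\chi\in\TT'$. Let $\Lambda'\subset\Lambda_\ell$ be the discrete group generated by $\Lambda$ and the supports of the $w_{ij}$. The elements of $T$ separate the points of $\Lambda'$, so they are dense in its Pontryagin dual. By continuity, \eqref{relation} holds for every unitary character of $\Lambda'$ whose restriction to $\Lambda$ lies in $\TT^\circ\cap\TT'$. Averaging over all such characters with a given restriction replaces $w_{ij}$ by $w^0_{ij}$. The new relation is holomorphic in $\chi\in\TT'$, and it holds on a nonempty open part of the maximal compact torus of $\TT$. Hence it holds on $\TT'$.

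\medskip
\emph{Step 3.} Let $\Lambda$ act on forms by pullback. For a closed $2$-form $\Omega$ on $W$, put
$$
I(\Omega)=\sum_{i,j}\int_{C_\infty\times D_\infty}(w_{ij}^0\gamma_i)\wedge\Omega\wedge\varepsilon_j.
$$
This defines a linear form on $H^2(W,\CC)$, and $I$ is continuous for locally uniform convergence. If $x$ is a closed $\chi^{-1}$-form on $C_\infty$ and $y$ is a closed $\chi$-form on $D_\infty$, then $x\wedge y$ descends to $W$ and
$$
I(x\wedge y)=\sum_{i,j}\chi(w^0_{ij})\,\langle\gamma_i(\chi),x\rangle\,\langle y,\varepsilon_j(\chi^{-1})\rangle.
$$
Taking a general $\chi\in\TT^\circ$, we see that $I\neq 0$. By Step 2, $I$ vanishes on the span $\mathcal{F}$ of the forms $\omega\wedge\omega'$ with $\omega\in F_{\chi^{-1}}(C)$, $\omega'\in F_\chi(D)$ and $\chi\in\TT'$.

It remains to show that $\mathcal F$ is dense in $H^0(W,\omega_W)$. Put $\mathcal{G}=\Phi_*\omega_{C\times D}$. Since $\Phi$ is finite, the group $H^i(J,\mathcal G\otimes P)$ vanishes for $i>2$. For $i=1,2$, it vanishes for all but finitely many $P\in\Pic^0(J)$, by the K\"unneth formula. As $g\geq 3$, the locus where it is nonzero has codimension greater than $i$ for each $i>0$, i.e., $\mathcal G$ is $M$-regular. By a theorem of Pareschi and Popa \cite[Proposition 2.13]{PP03}, it follows that the evaluation map
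$$
\bigoplus_{\nu}H^0(J,\mathcal G\otimes P_\nu)\otimes P_\nu^{-1}\longrightarrow\mathcal G
$$
is surjective for sufficiently many general $P_\nu\in\Pic^0(J)$.

Pulling back to $V$, we find finitely many $\Omega_\nu\in\mathcal F$ which generate the direct image of $\omega_W$. By Cartan's Theorem B, every holomorphic $2$-form on $W$ is a combination of the $\Omega_\nu$ whose coefficients are entire functions on $V$. Entire functions are locally uniform limits of linear combinations of exponentials $e^\lambda$ with $\lambda\in V^*$. Finally, $\mathcal F$ is stable under multiplication by $e^{\lambda(u-u')}$, which changes $\chi$ but not its line bundle. So $\mathcal F$ is dense, and $I$ vanishes on all holomorphic $2$-forms.

On a Stein surface, every class in $H^2(W,\CC)$ is represented by a holomorphic $2$-form. Hence $I=0$, a contradiction.
\end{proof}

\subsection{Invariant conjugacy classes}

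We need Raynaud's theorem \cite{Ray82}: if $E$ is a semistable bundle of rank $2$ and degree $2g-2$ on a curve of genus $g$, then $H^0(E\otimes P)=0$ for a general line bundle $P$ of degree $0$.

\begin{proposition}\label{noInvariants}
Let $\Dcal$ be a moving family. If the centralizer of $w\in\Delta_D$ in $\Pi_{\Dcal}$ has open image in $\pihat(B,o)$, then $w=1$.
\end{proposition}

\begin{proof}
Suppose that $w\neq 1$. We produce many closed twisted $1$-forms on the total space and conclude by an argument of Castelnuovo--de Franchis type.

Choose an open normal subgroup $N\subset\Delta_D$ with $w\notin N$ and pass to the covering defined by $\langle w\rangle N$. This preserves the hypothesis. So we may assume that $w$ has nonzero image in $H_1(D,\FF_p)$ for some $p\in\Sigma$. Let $g$ be the genus of $D$, and fix an isomorphism $\overline{\QQ}_p\cong\CC$. The characters of $p$-power order with $\chi(w)=1$ form a group $T_w\cong(\QQ_p/\ZZ_p)^{2g-1}$. Its closure $U_w\subset U(D)$ is a subtorus of real codimension at most one.

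\medskip
\emph{Step 1.} Let $\chi\in T_w$ have order $p^n>1$. Write $\chi=\zeta^{\rho}$, where $\zeta$ is a primitive $p^n$-th root of unity and $\rho\colon\pi_1(D)\to\ZZ/p^n$ is onto. In terms of standard generators $a_i,b_i$ of $\pi_1(D)$, a $\chi$-cocycle $c$ with values in $\ZZ_p[\zeta]$ is given by arbitrary values subject to
$$
\sum_i\Big(\frac{\chi(a_i)-1}{\zeta-1}\,c(b_i)-\frac{\chi(b_i)-1}{\zeta-1}\,c(a_i)\Big)=0.
$$
Modulo $\zeta-1$, this is the nontrivial equation $\bar\rho\cup\bar c=0$ on $H^1(D,\FF_p)$. Hence every solution $\bar c$ lifts to a cocycle, which extends continuously to $\Delta_D$. It follows that $c(w)\neq 0$ for some cocycle $c$, unless $\bar\rho$ lies on the line which is Poincar\'e dual to $w$.

The class $\bar\rho$ corresponds to the character $\chi^{p^{n-1}}$ of order $p$. Choose $\chi_1\in T_w$ of order $p$ outside the exceptional line. For each $n$, the solutions $\chi\in T_w$ of $\chi^{p^{n-1}}=\chi_1$ form a coset of $T_w[p^{n-1}]$. The union of these cosets is dense in $U_w$.

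\medskip
\emph{Step 2.} Let $\chi$ lie in this union and let $D'$ be its cyclic covering. By Step 1, the class of $w$ in $H_1(D',\QQ_p)\otimes\CC\cong H^1(D',\CC)$ has a nonzero component in the eigenspace of $\chi$ or $\chi^{-1}$. The class of $w$ and its deck translates are invariant under the monodromy over a finite \'etale covering of $B$. Hence so is this component. Taking a Hodge component, and conjugating if necessary, we obtain a nonzero invariant class in $F_{\chi}(D)$ or $F_{\chi^{-1}}(D)$. By the theorem of the fixed part, it extends to a closed holomorphic $1$-form on the total space of the family with fiber $D'$.

Let $S$ be the restriction of $\Dcal$ to a small disc through $o$ tangent to $\xi$. The disc lifts to all coverings of $B$. After projecting to eigenspaces, we get a set $\Xi$ of characters of finite order, with $\Xi\cup\Xi^{-1}$ dense in $U_w$, and for each $\chi\in\Xi$ a closed holomorphic $\chi$-form $\Omega_\chi$ on $S$ which is nonzero on every fiber.

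\medskip
\emph{Step 3.} As $\Xi$ is countable, there is a fiber $D_t$ of $S$ such that each $2$-form $\Omega_\chi\wedge\Omega_{\chi'}$ which vanishes along $D_t$ vanishes on $S$. Since $U_w$ has real codimension at most one, $\Xi$ is Zariski dense in $\Pic^0(D_t)$.

The bundle $E=\Omega^1_S|_{D_t}$ has rank $2$ and degree $2g-2$, and $H^0(E\otimes P_\chi)\neq 0$ for $\chi\in\Xi$. By Raynaud's theorem, $E$ has a line subbundle $E_0$ with $\deg(E/E_0)\leq g-2$. For general $P$, all sections of $E\otimes P$ lie in $E_0\otimes P$. After replacing $\Xi$ by a Zariski dense subset, we therefore have $\Omega_\chi\wedge\Omega_{\chi'}=0$ on $S$ for all $\chi,\chi'\in\Xi$.

Fix $\chi_0\in\Xi$ and write $\Omega_\chi=\varphi_\chi\Omega_{\chi_0}$. Both forms are closed, so $d\varphi_\chi\wedge\Omega_{\chi_0}=0$. A suitable power $f_\chi$ of $\varphi_\chi$ is a meromorphic function on $S$, and the differentials of all $f_\chi$ are proportional. The divisor $Z_\chi$ of $\varphi_\chi$ on $D_t$ has class $P_\chi\otimes P_{\chi_0}^{-1}$.

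The restrictions of the $f_\chi$ generate the function field of a quotient $\pi\colon D_t\to D_0$, say of degree $r$. A multiple of $Z_\chi$ is a pullback from $D_0$, so $rZ_\chi=\pi^*\pi_*Z_\chi$. By Zariski density, $\pi^*\Pic^0(D_0)=\Pic^0(D_t)$. Hence $r=1$, by the Riemann--Hurwitz formula.

Thus finitely many $f_\chi$ define a meromorphic map of rank one on $S$ which maps $D_t$ birationally onto an algebraic curve. Near a general point of $D_t$, the map takes its values in this curve by the constant rank theorem, and then it does so on all of $S$. So the fibers near $D_t$ dominate $D_t$, and they are isomorphic to it because they have the same genus. Then the period map is constant on the disc, which contradicts $\theta\neq 0$.
\end{proof}

\section{Proof of the main theorem}\label{proofs}

Let $L$ be the function field of $X$ and let $\widetilde L$ be the Galois extension of $L$ with group $\Pi_L$. Let $\widetilde M$ be the Galois extension of $M=K(Y)$ with group $\Pi_Y$. Both contain $\Kbar$. A dominant morphism $\Spec L\to Y$ induces the class of $\alpha\colon\Pi_L\to\Pi_Y$ if and only if the embedding $M\subset L$ extends to a $\Kbar$-embedding $\tilde\iota\colon\widetilde M\to\widetilde L$ with
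\begin{equation}\label{equivariant}
\tilde\iota\circ\alpha(\tau)=\tau\circ\tilde\iota\qquad\text{for all }\tau\in\Pi_L.
\end{equation}

\begin{proof}[Proof of Theorem \ref{mainTheorem}]
Two embeddings which satisfy \eqref{equivariant} for the same $\alpha$ induce the same map on $H^1(\Ybar_N,\ZZ_\ell)$ for every open $N\subset\Delta_Y$. By Lemmata \ref{covers} and \ref{unique}, they coincide. Hence \eqref{theMap} is injective.

Now let $\alpha\colon\Pi_X\to\Pi_Y$ be a homomorphism over $G_K$ with open image. We replace $Y$ by the covering defined by the image, which is non-isotrivial by Lemma \ref{covers}. Composing with $\Pi_L\to\Pi_X$, we get a surjection $\Pi_L\to\Pi_Y$, which we also call $\alpha$. We first realize $\alpha$ on cohomology, then on the whole group, and finally extend the morphism to $X$.

\begin{claim}
Let $Y$ be projective and non-isotrivial of genus at least $3$, and let $\alpha\colon\Pi_L\to\Pi_Y$ be a surjection over $G_K$. Then there is a dominant morphism $f\colon\Spec(L\Kbar)\to Y_{\Kbar}$ with $f^*=\alpha^*$ on $H^1(\,\cdot\,,\ZZ_\ell)$.
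\end{claim}

To prove this, we may replace $K$ by $K\kbar$ and assume that $k$ is algebraically closed. Let $Z$ be a smooth projective model of $L$ over $K$, of dimension $n$. The decomposition group of a prime divisor of $Z$ has open image in $G_K$. It centralizes the inertia group, since $K$ contains all roots of unity. By Lemma \ref{spreading} and Proposition \ref{noInvariants}, $\alpha$ kills this inertia group. By purity of the branch locus, $\alpha$ factors through $\Pi_Z$.

Embed $Z$ in a projective space. Let $G$ be the Grassmannian of linear subspaces of codimension $n-1$ and let $Z'\subset Z\times G$ be the incidence variety. The generic fiber $X'$ of $Z'\to G$ is a smooth projective curve over $K'=K(G)$, and $\Delta_{X'}\to\Delta_Z$ is surjective by the Lefschetz theorem. So $\alpha$ induces a surjection $\Pi_{X'}\to\Pi_{Y_{K'}}$ over $G_{K'}$. In particular, $X'$ has genus at least $2$.

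By Lemma \ref{spreading}\,(a), we obtain a surjection $\Pi_{\Ccal}\to\Pi_{\Dcal}$ with $\Dcal$ moving. Proposition \ref{hodge} applies to it and to its restrictions over open subgroups of $\Pi_{\Dcal}$. Thus the hypothesis of Proposition \ref{torelli} holds. With Lemma \ref{spreading}\,(b), we get a morphism $X'\to Y$ over $\overline{K'}$ which induces $\alpha^*$ on $H^1$. Its Galois conjugates induce the same map, so it is defined over $K'$ by Lemma \ref{unique}.

We now have a rational map from $Z'$ to $Y$. It factors through $Z$, because the fibers of $Z'\to Z$ are Grassmannians. The resulting map induces $\alpha^*$, since $H^1(\Delta_Z,\ZZ_\ell)$ injects into $H^1(\Delta_{X'},\ZZ_\ell)$. This proves the Claim.

\medskip
We return to an arbitrary $Y$. Let $N$ run through the sufficiently small open characteristic subgroups of $\Delta_Y$, which form a basis of neighbourhoods of $1$. By Lemma \ref{covers}, the Claim applies to $\Ybar_N$ over a finite extension of $K$. It gives a $\Kbar$-embedding
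$$
\iota_N\colon\widetilde M^{N}\longrightarrow\widetilde L^{\alpha^{-1}(N)}
$$
which induces $\alpha^*$ on $H^1(\Ybar_N,\ZZ_\ell)\subset H^1(N,\ZZ_\ell)$. By Lemma \ref{unique}, this property determines $\iota_N$, and $\iota_{N'}$ extends $\iota_N$ for $N'\subset N$. For $\tau\in\Pi_L$, the map $\tau\circ\iota_N\circ\alpha(\tau)^{-1}$ is a $\Kbar$-embedding with the same property, so it equals $\iota_N$. Therefore the union of the $\iota_N$ satisfies \eqref{equivariant}. Taking invariants, we obtain a dominant $K$-morphism $f\colon\Spec L\to Y$ which induces $\alpha$.

\medskip
Finally, let $X$ be a variety. On a finite \'etale covering of $X_{\Kbar}$, the map $f$ lifts to a rational map to a curve $\Ybar_N$ of positive genus, and such a map is a morphism. So $f$ extends to a morphism $X\to\Ybar$. Suppose that its image contains a cusp. The fiber over this cusp contains a prime divisor, whose inertia group in $\Pi_L$ maps onto an open subgroup of a cuspidal inertia group of $\Delta_Y$. This subgroup is nontrivial, which is impossible because $\alpha$ factors through $\Pi_X$. Hence $f$ maps $X$ to $Y$.
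\end{proof}

For the corollary, we recover the addition of a field from its multiplication, as is usual in birational anabelian geometry (see \cite{BT12}).

\begin{proof}[Proof of Corollary \ref{birational}]
Let $\kappa\colon L^*\to H^1(\Delta_L,\ZZ_\ell(1))$ be the Kummer map, and similarly for $M$. Its kernel is $K^*$, since $\kappa(x)$ determines the divisor of $x$ on a smooth projective model. Let $\alpha\colon\Pi_L\to\Pi_M$ be a homomorphism over $G_K$ with open image. An embedding $\iota$ which induces $\alpha$ satisfies
\begin{equation}\label{kummer}
\kappa\circ\iota=\alpha^*\circ\kappa.
\end{equation}
For $x\in M\setminus K$, this determines $\iota(x)$ and $\iota(x)+1$ up to factors in $K^*$, and hence it determines $\iota(x)$. This proves injectivity.

Next, we construct an embedding which satisfies \eqref{kummer}. Choose $t\in K$ transcendental over $k$. Every nonempty open subset $Y$ of $\PP^1_K\setminus\{0,1,\infty,t\}$ is hyperbolic and non-isotrivial. An element $x\in M\setminus K$ is a dominant morphism $\Spec M\to Y$. By Theorem \ref{mainTheorem}, there is a unique $\iota(x)\in L\setminus K$ with $\iota(x)_*=x_*\circ\alpha$ up to conjugation. By uniqueness, $\iota(x)$ does not depend on $Y$, and
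\begin{equation}\label{affine}
\iota(ax+b)=a\,\iota(x)+b\qquad\text{for }a\in K^*,\ b\in K.
\end{equation}
Let $\iota$ be the identity on $K$. Then \eqref{kummer} holds, so $\iota(xy)\in K^*\iota(x)\iota(y)$ for $x,y\in M^*$.

We show that $\iota(x+y)=\iota(x)+\iota(y)$. If $1,x,y$ are linearly dependent over $K$, this follows from \eqref{affine}. Otherwise $1,\iota(x),\iota(y)$ are independent too, since a relation $\iota(y)=\iota(ax+b)$ would give $\iota(y/(ax+b))\in K$. From $x+y=y(1+x/y)$ we get
$$
\iota(x+y)=c_1\iota(x)+c_2\iota(y)\qquad\text{with }c_1,c_2\in K.
$$
In the same way, $\iota(x+y)+1=\iota((x+1)+y)$ is a linear combination of $\iota(x)+1$ and $\iota(y)$. This forces $c_1=1$, and $c_2=1$ by symmetry. For $x\neq 0$ and $y\notin K$, we now compare $\iota(xy)\in K^*\iota(x)\iota(y)$ with $\iota(xy)+\iota(x)\in K^*\iota(x)(\iota(y)+1)$ and find $\iota(xy)=\iota(x)\iota(y)$. So $\iota$ is a $K$-embedding.

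Let $\widetilde M$ now be the Galois extension of $M$ with group $\Pi_M$. We apply the construction to the open subgroups of $\Pi_M$ and their preimages, over finite extensions of $K$. For every open $N\subset\Delta_M$, this gives a unique $\Kbar$-embedding $\widetilde M^N\to\widetilde L^{\alpha^{-1}(N)}$ which satisfies the analogue of \eqref{kummer}. By uniqueness, these embeddings glue to an embedding $\tilde\iota$, and $\tau\circ\tilde\iota\circ\alpha(\tau)^{-1}=\tilde\iota$ for all $\tau\in\Pi_L$. Hence $\iota$ induces $\alpha$.
\end{proof}

\begin{remark}
Non-isotriviality cannot be dropped from Theorem \ref{mainTheorem}. For a constant curve $Y$ of genus at least $2$ over $K=\CC(t)$, we have $\Pi_Y=\Delta_Y\times G_K$. Thus every element of the infinite group $\Out(\Delta_Y)$ is compatible with the Galois action, while $\Aut_K(Y)$ is finite.
\end{remark}

\begin{example}
Let $Y$ be the generic fiber of a Kodaira fibration over a projective complex curve. The family has no singular fibers, so there is no local monodromy to which the theory of Dehn twists could be applied. Theorem \ref{mainTheorem} still shows, for a single prime $\ell$, that a smooth variety $X$ over the same function field dominates $Y$ if and only if there is a homomorphism $\Pi_X\to\Pi_Y$ over $G_K$ with open image.
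\end{example}

\end{document}
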